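\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\O{{\mathcal O}}
\def\L{{\mathcal L}}
\def\H{{\mathcal H}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Sp{\mathrm{Sp}}
\def\HT{\mathrm{HT}}
\def\RS{\mathrm{RS}}
\def\ord{\mathrm{ord}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rems}[thm]{Remarks}
\title{Hyperelliptic jacobians and self-dual codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $K$ be a field of characteristic $0$ and $J(C_f)$ the jacobian of a hyperelliptic curve
$$C_f:y^2=f(x).$$
A theorem of Zarhin \cite{Z1} says that the geometric endomorphism ring of $J(C_f)$ is $\Z$ as soon as $f\in K[x]$ has degree at least $5$ and symmetric or alternating Galois group. In \cite{Z2} he isolated the property of the Galois module $J(C_f)_2$ of points of order $2$ that is responsible for this, namely very simplicity. Later he treated polynomials $f=hp$ where $h$ has large Galois group and $p$ is a product of one or two linear factors over $K$ \cite{Z3}, \cite{Z4}.

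These arguments require the Galois group of $h$ to remain large over a field of definition of the curve. They say nothing when $p$ has arbitrary complex coefficients, since the field generated by these may contain all the roots of $h$. Yet one has to allow every such $p$ in order to know whether a {\sl family} of jacobians has a member with complex multiplication.

We show that a large Galois group of the factor $h$ controls almost all of the jacobian, {\sl whatever the other factor is}. If $h$ has symmetric or alternating Galois group and $C_{hp}$ has genus $g$, then up to isogeny and a factor of dimension $O((1+\deg p)\log g)$, the jacobian is simple, has endomorphism ring $\Z$ and has the full symplectic group as Hodge group. For instance, there is a constant $c'>0$ such that for large $m$ no curve
$$y^2=(x^m-x-1)\,p(x),\qquad p\in\C[x],\quad \deg p\le c'm/\log m,$$
with squarefree right-hand side has a jacobian of CM type. This gives explicit families with at least a constant times $g/\log g$ moduli and no CM fibre at all. For comparison, the Andr\'e--Oort theorem \cite{Ts} shows that the CM fibres of a Hodge generic family are not Zariski dense. The recent work \cite{Ch} on the Coleman--Oort conjecture gives finiteness in each large genus, with no bound on their number or heights.

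The proof still takes place in $J(C_f)_2$, but the Galois action is replaced by a structure that survives every extension of the ground field. Endomorphisms preserve the $2$-adic Hodge--Tate filtration, and hence its reduction, a subspace of $J(C_f)_2\otimes\overline{\F}_2$. We compute this subspace for every hyperelliptic curve: it comes from the self-dual Reed--Solomon code on the branch points. Changing the $2$-adic place permutes the roots of $h$ and moves those of $p$ in an unknown way. We then prove that $\deg p$ free parameters cannot compensate for all these permutations.

The reduction of the Hodge--Tate filtration has been studied on Shimura varieties; see \cite{An}. The zeros of $f'$ modulo $2$, which enter our computation, are known to govern the stable reduction of $C_f$; see \cite{Ma}, \cite{FY}. That extra endomorphisms are $p$-adically sparse in a family was proved by Maulik and Poonen \cite{MP}; Theorem \ref{oneroot} is an explicit statement of that kind. The weights in \S\ref{perm} follow the idea of the weighted majority algorithm \cite{LW}.

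The results are stated in \S\ref{mainr}. Section \ref{codes} contains elementary properties of the codes, and \S\ref{order2} identifies them with the reduced Hodge--Tate filtration. In \S\ref{perm} we study how permutations act on algebraic families of self-dual codes. The main theorem is proved in \S\ref{mainp}. The last section treats a linear factor $p$.

\section{Main results}\label{mainr}

Ground fields of curves and abelian varieties have characteristic $0$. We write $\End(X)$ for the geometric endomorphism ring of an abelian variety $X$ and put $\End^0(X)=\End(X)\otimes\Q$. The Hodge group of $X$ is taken with respect to any complex embedding of a finitely generated field of definition.

\begin{thm}\label{main}
There is an absolute constant $c$ with the following property. Let $h\in K[x]$ be a separable polynomial of degree $m$ whose Galois group over $K$ is ${\mathbf S}_m$ or ${\mathbf A}_m$. Let $F$ be any algebraically closed field containing $K$, and $p\in F[x]$ any polynomial such that $f=hp$ is separable. Suppose that the genus $g\ge2$ of $C_f$ satisfies
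$$g>c\,(1+\deg p)\log g.$$
Then $J(C_f)$ is isogenous to a product $A\times B$ such that:
\begin{enumerate}
\item[(a)] $\dim B\le c\,(1+\deg p)\log g$ and $\dim B<\dim A$;
\item[(b)] $\End(A)=\Z$;
\item[(c)] the Hodge group of $A$ is $\Sp_{2\dim A}$.
\end{enumerate}
\end{thm}

By (a) and (b) we have $\End^0(J(C_f))=\Q\times\End^0(B)$, with $A$ simple of dimension greater than $g/2$. This gives the following.

\begin{cor}
Under the same assumptions $J(C_f)$ is not of CM type and is not isogenous to a product of elliptic curves. No number field other than $\Q$ admits a unital embedding in $\End^0(J(C_f))$.
\end{cor}

\begin{rems}
(i) The polynomial $x^m-x-1$ has group ${\mathbf S}_m$ over $\Q$ \cite{Os}, which gives the example in the Introduction. Given $h$, only finitely many monic $p$ of a given degree yield the same curve, so the family has $\deg p$ moduli.

(ii) The range of $\deg p$ is best possible up to a factor $O(\log m)$. Indeed, if $p(x)=h(-x)$ then $f$ is even, and $J(C_f)$ splits into two factors of dimension about $g/2$.

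(iii) We do not prove that $B=0$, and we do not know whether the logarithm is needed.
\end{rems}

Let $\C_2$ be the completed algebraic closure of $\Q_2$, let $\O$ be its ring of integers and $k=\overline{\F}_2$ its residue field. If $M$ is a free $\O$-module of finite rank and $U\subset M\otimes\C_2$ is a subspace, the {\sl reduction} $\overline U\subset M\otimes k$ is the image of $U\cap M$. It has the same dimension as $U$, and its Pl\"ucker point is the reduction of that of $U$.

Let $\Omega$ be a set of $n=2g+2$ elements. We give $k^\Omega$ the form $\langle v,w\rangle=\sum v_\alpha w_\alpha$, and write $(k^\Omega)^0$ for the orthogonal complement of the constant vector $1$. A {\sl self-dual code} is a subspace equal to its orthogonal complement. It lies in $(k^\Omega)^0$, because $\langle v,v\rangle=\langle v,1\rangle^2$, and therefore it contains $1$.

\begin{defn}
Let $z:\Omega\to\C_2$ be injective and $f=\prod(x-z_\alpha)$. We denote by $\L(z)\subset k^\Omega$ the reduction of
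$$\mathcal C(z)=\Bigl\{\bigl(u(z_\alpha)/\sqrt{f'(z_\alpha)}\bigr)_{\alpha\in\Omega}\ \Big|\ u\in\C_2[x],\ \deg u\le g\Bigr\}\subset\C_2^\Omega.$$
It does not depend on the choice of square roots.
\end{defn}

For this $f$ put $J=J(C_f)$, and let $T$ be the $2$-adic Tate module of $J$. There is a canonical isomorphism
$$T/2T=J_2\cong(\F_2^\Omega)^0/\F_2\cdot1$$
(\cite[Th.~5.1]{Z2}, \cite[Ch.~IIIa]{Mu}). Let $\H\subset T\otimes\C_2$ be the Hodge--Tate filtration; its definition is recalled in \S\ref{order2}.

\begin{thm}\label{HT}
For every $z$ we have $\overline\H=\L(z)/k\cdot1$. In particular, this subspace of $J_2\otimes k$ is stable under $\End(J)$.
\end{thm}

No assumption is made here on the relative position of the roots. When they are distinct modulo the maximal ideal, Theorem \ref{HT} gives a criterion that involves no Galois group.

\begin{thm}\label{oneroot}
Let $h\in\O[x]$ be monic of odd degree $m\ge5$. Suppose that the reductions of its roots are distinct and lie in $\F_q\subset k$. Let $t\in\O$ have reduction outside $\F_{q^2}$. Then $\End(J(C_f))=\Z$ for $f=(x-t)h(x)$.
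\end{thm}

\section{Codes attached to polynomials}\label{codes}

We have $\sum u(z_\alpha)/f'(z_\alpha)=0$ whenever $\deg u\le n-2$. So $\mathcal C(z)$ is isotropic of dimension $n/2$, and $\L(z)$ is a self-dual code. In the same way, if $Z\subset k$ has even cardinality and $\varphi=\prod_{a\in Z}(x-a)$, then the Reed--Solomon code
$$\RS(Z)=\Bigl\{\bigl(u(a)/\sqrt{\varphi'(a)}\bigr)_{a\in Z}\ \Big|\ u\in k[x],\ \deg u<\#Z/2\Bigr\}$$
is self-dual. If the $z_\alpha$ are integral with distinct reductions, $\L(z)$ is the Reed--Solomon code on these reductions.

The squares of the entries of a vector in $\mathcal C(z)$ are the residues of $u^2dx/f$. The set of these differentials does not depend on the coordinate $x$ on $\P^1$, as long as all $z_\alpha$ are finite. Hence neither does $\L(z)$.

Call a coordinate {\sl integral} if all $z_\alpha$ lie in $\O$. Given such a coordinate, write $\bar f=s^2\varphi$ with $\varphi$ monic and squarefree. Let $Z$ be the set of roots of $\varphi$; its cardinality is even. For $v\in k^\Omega$ and $a\in k$ put
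$$v[a]=\sum_{\bar z_\alpha=a}v_\alpha.$$

\begin{lem}\label{local}
Let $v\in(k^\Omega)^0$. Suppose that $(v[a])_{a\in Z}\in\RS(Z)$ for every integral coordinate with $Z\ne\emptyset$. Then $v\in\L(z)$.
\end{lem}

\begin{proof}
It suffices to show that $\langle v,w\rangle=0$ for $w\in\L(z)$. Lift $w$ to an integral vector $\tilde w\in\mathcal C(z)$. In any integral coordinate we have $\sum\tilde w_\alpha^2/(x-z_\alpha)=u^2/f$ with $u\in\O[x]$. Therefore
$$(\bar u/s)^2=\varphi\sum_a\frac{w[a]^2}{x-a}.$$
The left side is a square and the right side has at most simple poles. So $\bar u/s$ is a polynomial of degree less than $\#Z/2$, and is zero if $Z$ is empty. It follows that $w[a]=0$ for $a\notin Z$ and that $(w[a])_{a\in Z}\in\RS(Z)$. Thus
\begin{equation}\label{vertex}
\sum_a v[a]\,w[a]=0
\end{equation}
in every integral coordinate.

Consider the dual tree of the stable reduction of $(\P^1,z)$, with one leg for each $\alpha\in\Omega$. Each vertex has an integral coordinate in which the residues $\bar z_\alpha$ correspond to the edges and legs at that vertex. Add up \eqref{vertex} over the vertices. The leg $\alpha$ contributes $v_\alpha w_\alpha$. An edge which divides $\Omega$ into $S$ and $S'$ contributes
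$$\Bigl(\sum_S v_\alpha\Bigr)\Bigl(\sum_S w_\alpha\Bigr)+\Bigl(\sum_{S'} v_\alpha\Bigr)\Bigl(\sum_{S'} w_\alpha\Bigr).$$
This vanishes, since $v,w\in(k^\Omega)^0$ and the characteristic is $2$.
\end{proof}

By the {\sl degree} of a closed subset of a projective space we mean the sum of the degrees of its irreducible components. Grassmannians and their products carry the Pl\"ucker and Segre embeddings.

\begin{lem}\label{degree}
Consider a map from a nonempty open subset of the affine $e$-space over $\C_2$ to a projective space, given by polynomials of degree at most $b$, where $b\ge1$. The image and its Zariski closure have the same set of reductions. This set is closed, of dimension at most $e$ and degree at most $b^e$.
\end{lem}

\begin{proof}
The Zariski closure $\mathcal Y$ has dimension at most $e$ and, by B\'ezout's theorem, degree at most $b^e$. Its schematic closure over $\O$ is flat. The special fibre thus has the same Hilbert polynomial as $\mathcal Y$, and its $k$-points are the reductions of the points of $\mathcal Y$. Finally, the image contains a dense Zariski open subset of $\mathcal Y$. Such a subset is dense for the $2$-adic topology, and reduction is locally constant.
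\end{proof}

\begin{cor}\label{family}
Let $\Omega_0\subset\Omega$ have $n-r$ elements, and fix an injective map $\Omega_0\to\C_2$. As $z$ runs through its injective extensions to $\Omega$, the codes $\L(z)$ form a closed set of dimension at most $r$ and degree at most $n^{2r}$.
\end{cor}

\begin{proof}
Let $\Delta(S)$ be the Vandermonde determinant of $(z_\alpha)_{\alpha\in S}$. For $\#S=n/2$, the square of the corresponding Pl\"ucker coordinate of $\mathcal C(z)$ is
$$\Delta(S)^2\Big/\prod_{\alpha\in S}f'(z_\alpha)=\pm\Delta(S)\Delta(\Omega\setminus S)/\Delta(\Omega).$$
The numerators are polynomials of degree at most $n^2$ in the $r$ free variables. Apply Lemma \ref{degree} to them. Then apply the inverse of the Frobenius automorphism of $k$ to the coordinates; this preserves dimensions and degrees.
\end{proof}

These numerators are the products that occur in Thomae's formula \cite[Ch.~IIIa, \S8]{Mu}, so one may view Theorem \ref{HT} as a $2$-adic counterpart of that formula.

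\section{Points of order $2$ and the Hodge--Tate filtration}\label{order2}

For a smooth rigid space $X$ over $\C_2$ there is a $\Z_2$-linear Hodge--Tate map
$$\HT:H^1(X,\Z_2(1))\to H^0(X,\Omega^1_X).$$
It is functorial in $X$ and sends the Kummer class of a unit $u$ to $du/u$ \cite[\S3, Lemma~3.24]{Sch}. For abelian varieties it goes back to Tate \cite{Ta}.

Let $C=C_f$. Then $T=H^1(C,\Z_2(1))=H^1(J,\Z_2(1))$, and $\H$ is by definition the kernel of
$$\HT:T\otimes\C_2\to H^0(C,\Omega^1_C)=H^0(J,\Omega_J^1).$$
Clearly $\dim\H\ge g$. By functoriality, $\H$ is stable under $\End(J)$.

Let $\xi\in T$. Choose integers $n_\alpha$ with sum $0$ such that $(n_\alpha\bmod2)$ represents $\xi\bmod2$, and put $\phi=\prod(x-z_\alpha)^{n_\alpha}$. The image of $\xi$ in $H^1(C,\mu_2)$ is the class of the double cover obtained by adjoining $\sqrt\phi$.

\begin{lem}\label{disc}
Consider an analytic map from the open disc $|w|<1$ to the part of $C$ where $x$ is finite and $y\neq0$. The pullback of $\HT(\xi)-d\phi/\phi$ has the form $\theta(w)dw$ with $|\theta(0)|\le|2|$.
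\end{lem}

\begin{proof}
Take $\rho'<\rho<1$ in $|\C_2^*|$. The closed disc of radius $\rho$ has trivial Picard group. On it, $\xi\bmod 2^\nu$ is therefore the Kummer class of a unit $u_\nu$. We may take
$$u_1=\phi/\phi(0),\qquad u_{\nu+1}=u_\nu s_\nu^{2^\nu},$$
with units $s_\nu$ such that $s_\nu(0)=1$. For $|w|\le\rho'$ we have $|s_\nu-1|\le\rho'/\rho$. Hence the product $s=\prod_{\nu\ge1}s_\nu^{2^{\nu-1}}$ converges to a unit on the disc of radius $\rho'$. There $\xi$ is the Kummer class of $u_1s^2$, so that $\theta\,dw=2\,ds/s$. This gives $|\theta(0)|\le|2|/\rho'$. Let $\rho'$ tend to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HT}]
Since $\dim\overline\H\ge g=\dim\L(z)-1$, it is enough to prove that $\overline\H\subset\L(z)/k\cdot1$.

{\bf Step 1}. Let $\xi_1,\dots,\xi_{2g}$ be a basis of $T$, with integers $n_{i\alpha}$ and functions $\phi_i$ as above. Let $\sum b_i\xi_i\in\H$ with $b_i\in\O$. Put $\tilde v_\alpha=\sum_i b_in_{i\alpha}$, so that $\sum\tilde v_\alpha=0$. Let $v\in(k^\Omega)^0$ be the reduction of $\tilde v$. We must show that $v\in\L(z)$. Consider
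$$\eta\,dx=\sum_i b_i\frac{d\phi_i}{\phi_i}=\sum_\alpha\frac{\tilde v_\alpha\,dx}{x-z_\alpha}.$$
This differential does not depend on the coordinate. Since $\sum b_i\HT(\xi_i)=0$, every disc $w\mapsto(x(w),y(w))$ as in Lemma \ref{disc} satisfies
\begin{equation}\label{small}
|\eta(x(0))\,x'(0)|\le|2|.
\end{equation}

{\bf Step 2}. Fix an integral coordinate with $Z\ne\emptyset$. Then $d\bar f/\bar f=d\varphi/\varphi\ne0$. Assume that $\bar\eta\ne0$. We claim that at each point of $\P^1(k)$
\begin{equation}\label{orders}
2\,\ord(\bar\eta\,dx)+1\ge\ord(d\varphi/\varphi).
\end{equation}
Both differentials are unchanged by a transformation in $\mathrm{PGL}_2(\O)$ that keeps the $z_\alpha$ integral. So we may assume that the point is $0$. Let $\nu$ and $\mu$ be the orders at $0$ of $\bar\eta$ and $\varphi'/\varphi$.

Take $a\in\O$ with $|a|=\rho<1$ close to $1$. On the circle $|x|=\rho$ the function $|f|$ is constant, $|\eta|=\rho^\nu$ and $|f'/f|=\rho^\mu$. We may also assume that $\varepsilon:=\rho^{1+\mu}>|2|$. The polynomial
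$$P(X)=f(a+aX)/f(a)=1+\sum_{j\ge1}p_jX^j$$
has absolute value $1$ for $|X|<1$, and $|P'(X)|=\varepsilon$ there. Hence $p_j\in\O$, $|p_1|=\varepsilon$ and $|p_j|\le\varepsilon$ for odd $j$. Put $R=1+\sum_{j\ge1}\sqrt{p_{2j}}\,X^j$. Since $\varepsilon>|2|$, we get
$$P=R^2+\gamma XG,\qquad |\gamma|=\varepsilon,\quad G\in1+X\O[X].$$

Substitute $x=a+aX$ and $y=\sqrt{f(a)}\,(R(X)+\sqrt\gamma\,w)$. The equation of $C$ becomes
$$XG(X)=w^2+\beta R(X)w,\qquad\beta=2/\sqrt\gamma\in\O.$$
It has a solution $X(w)\in w\O[[w]]$, and $X'(0)=\beta$. This defines a disc as in Lemma \ref{disc}, with $x(0)=a$ and $x'(0)=a\beta$. Now \eqref{small} reads $\rho^{\nu+1}\le\rho^{(1+\mu)/2}$, which is \eqref{orders}.

{\bf Step 3}. In characteristic $2$ we can write $\varphi'=\psi^2$ with $\psi\in k[x]$. Put $u=\bar\eta\varphi/\psi\in k(x)$. By \eqref{orders}, the differential
$$(\bar\eta\,dx)^2\big/(d\varphi/\varphi)=u^2dx/\varphi$$
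has at most simple poles on $\P^1$. Hence $u$ is a polynomial of degree less than $\#Z/2$. For $a\in Z$ the residue of $\bar\eta\,dx=u\psi\,dx/\varphi$ is
$$v[a]=u(a)/\sqrt{\varphi'(a)}.$$
So $(v[a])_{a\in Z}\in\RS(Z)$. The same is trivially true if $\bar\eta=0$. Lemma \ref{local} now gives $v\in\L(z)$.
\end{proof}

\section{Permutations and families of self-dual codes}\label{perm}

In this section $\Omega_0\subset\Omega$ has $m=n-r$ elements. Permutations of $\Omega_0$ act on $k^\Omega$, fixing the other coordinates. If $W$ is a subspace and $\L$ is a self-dual code, then $W^\perp\cap\L=(W+\L)^\perp$. Hence
\begin{equation}\label{dual}
\dim(W^\perp\cap\L)-\tfrac12\dim W^\perp=\dim(W\cap\L)-\tfrac12\dim W.
\end{equation}

\begin{thm}\label{mix}
There is an absolute constant $c_1$ with the following property. Let $d\le n/2$. Let $Y$ be a closed set of pairs $(W,\L)$, where $W\subset k^\Omega$ has dimension $d$ and $\L$ is a self-dual code. Assume that $Y$ has dimension at most $e$ and degree at most $D$. Suppose that for every even permutation $\sigma$ of $\Omega_0$ there is $(W,\L)\in Y$ with
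$$\dim(\sigma W\cap\L)\ge d/2.$$
Then $d\le c_1\bigl(r+(e+1)\log n+\log D\bigr)$.
\end{thm}

Choose $a,b\in\Omega_0$ independently and uniformly at random. Let $\tau$ be the transposition $(a\,b)$, or the identity if $a=b$. For $U\subset k^\Omega$ let $E(U)$ be the event that $v_a=v_b$ for all $v\in U$.

\begin{lem}\label{prob}
If $U\subset U^\perp$, then
$$m-2\dim U+2r\ge0\quad\text{and}\quad
\Pr(E(U))\le\Bigl(\frac{m-2\dim U+2r}{m}\Bigr)^2+\frac4m.$$
\end{lem}

\begin{proof}
Call two points of $\Omega_0$ equivalent if every $v\in U$ has the same value at both. Let $m_1,m_2,\dots$ be the sizes of the classes, with $m_i>2$ exactly for $i\le t$. Consider the vectors of $U$ that vanish on the first $t$ classes and outside $\Omega_0$. They form an isotropic space of dimension at least $\dim U-t-r$, inside a nondegenerate space of dimension $m-\sum_{i\le t}m_i$. Therefore
$$\sum_{i\le t}(m_i-2)\le m-2\dim U+2r.$$
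It remains to note that $m^2\Pr(E(U))=\sum m_i^2\le\sum_{i\le t}(m_i-2)^2+4m$.
\end{proof}

In proving Theorem \ref{mix} we may assume that $d\ge100(r+1)$, and we do so from now on. Put
$$\kappa=d/m,\qquad\lambda=5/4,\qquad \omega(\delta)=\lambda^{\max(\delta-\lceil2d/5\rceil,\,0)}.$$
Since $r\le n/200$, we have $\kappa\le0.503$. Also $4/m\le0.04\kappa$.

\begin{lem}\label{drift}
Let $\dim W=d$ and let $\L$ be self-dual. Put $\delta=\dim(W\cap\L)$ and $\delta'=\dim(\tau W\cap\L)$. Then $|\delta'-\delta|\le1$, and the expectation of $\omega(\delta')$ is at most $(1-\kappa/25)\,\omega(\delta)+\lambda$.
\end{lem}

\begin{proof}
Let $u$ be the sum of the basis vectors indexed by $a$ and $b$. Then $\tau v=v+\langle v,u\rangle u$, which gives $|\delta'-\delta|\le1$. If $\delta\le\lceil2d/5\rceil$ then $\omega(\delta')\le\lambda$. So assume that $\delta>\lceil2d/5\rceil$.

Put $E_1=E(W\cap\L)$ and $E_2=E(W^\perp\cap\L)$. If $E_2$ fails then $u\notin W+\L$, and consequently
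$$\tau W\cap\L=W\cap\L\cap u^\perp.$$
In that case $\delta'\le\delta$, and $\delta'=\delta-1$ if $E_1$ fails too. By \eqref{dual} we may exchange the roles of $W$ and $W^\perp$, so $\delta'\le\delta$ also holds whenever $E_1$ fails.

We have $\dim(W^\perp\cap\L)=n/2-d+\delta$ and $r\le d/100$. Lemma \ref{prob} gives
\begin{align*}
\Pr(E_1)&\le(1-0.78\kappa)^2+0.04\kappa\le1-1.2\kappa,\\
\Pr(E_2)&\le(1.21\kappa)^2+0.04\kappa\le0.8\kappa.
\end{align*}
Let $\pi\le0.8\kappa$ be the probability that both events occur. The dimension goes up with probability at most $\pi$. It goes down with probability at least
$$1-\Pr(E_1)-\Pr(E_2)+\pi\ge0.4\kappa+\pi.$$
Hence the expectation of $\omega(\delta')/\omega(\delta)=\lambda^{\delta'-\delta}$ is at most
$$1-\tfrac15(0.4\kappa+\pi)+\tfrac14\pi\le1-\kappa/25.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mix}]
Put $N=10m$. We shall choose permutations $\sigma_0=1$ and $\sigma_{j+1}=\tau_j\sigma_j$ for $j<N$, each $\tau_j$ being a transposition or the identity. For $y=(W,\L)$ put $\delta_j(y)=\dim(\sigma_jW\cap\L)$. For an irreducible closed set $X\subset Y$ let $\delta_j(X)$ be the minimum of $\delta_j$ on $X$.

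The points of $X$ with $\delta_j(y)>\delta_j(X)$ lie in a hyperplane that does not contain $X$. Indeed, $\sigma_jW\cap\L$ is the intersection of $\sigma_jW\oplus\L$ with the diagonal of $k^\Omega\oplus k^\Omega$. A lower bound for its dimension is a Schubert condition. It is thus given by linear equations in the Pl\"ucker coordinates of $\sigma_jW\oplus\L$, and these are linear in the Segre coordinates of $y$.

{\bf Step 1}. At time $j$ we keep a finite list of pairs $(X,\ell)$, where $X\subset Y$ is irreducible and closed and $\ell\ge\delta_j(X)$ is an integer. The list will have the property
\begin{itemize}
\item[$(*)$] for every $y\in Y$ there is a listed pair $(X,\ell)$ with $y\in X$ and $\delta_j(y)\le\ell$.
\end{itemize}
At time $0$ we list the components of $Y$, each with $\ell=d$.

Once $\tau_j$ is chosen, we treat each pair $(X,\ell)$ as follows. Take a hyperplane $H\not\supset X$ that contains all $y\in X$ with $\delta_{j+1}(y)>\delta_{j+1}(X)$. Replace $(X,\ell)$ by $(X,\delta_{j+1}(X))$. Then add $(X',\ell+1)$ for every component $X'$ of $X\cap H$ with $\delta_{j+1}(X')\le\ell+1$. Since $\delta_{j+1}\le\delta_j+1$, property $(*)$ is preserved.

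{\bf Step 2}. Give $X$ the mass $\mu(X)=N^{\dim X}\deg X$. Summing over the list at time $j$, put
$$M_j=\sum\mu(X),\qquad\Phi_j=\sum\mu(X)\,\omega(\ell).$$
By B\'ezout's theorem, the sets $X'$ that arise from $X$ have total mass at most $\mu(X)/N$. Hence $M_j\le(1+1/N)^jM_0\le3M_0$, and
$$\Phi_{j+1}\le\sum\mu(X)\,\omega(\delta_{j+1}(X))+\frac\lambda N\Phi_j,$$
where the sum is over the list at time $j$.

In each listed $X$ pick a point $y$ with $\delta_j(y)=\delta_j(X)\le\ell$. For any choice of $\tau_j$ we have $\delta_{j+1}(X)\le\delta_{j+1}(y)$. By Lemma \ref{drift}, for random $\tau_j$ the last sum has expectation at most $(1-\kappa/25)\Phi_j+\lambda M_j$. Choose $\tau_j$ for which the sum does not exceed this bound. As $\lambda/N\le\kappa/800$, we obtain
$$\Phi_{j+1}\le(1-\kappa/30)\,\Phi_j+4M_0.$$

{\bf Step 3}. We have $\Phi_0\le\lambda^dM_0$ and $(1-\kappa/30)^N\le\exp(-d/3)\le\lambda^{-d}$. Therefore
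$$\Phi_N\le M_0+120M_0/\kappa\le2nM_0\le2nDN^e.$$
Every mass is at least $1$. So $(*)$ gives $\omega(\delta_N(y))\le2nDN^e$ for all $y\in Y$. Multiply $\sigma_N$ by one more transposition, if necessary, to make it even. The hypothesis of the theorem then yields
$$\frac d2\le\frac{2d}5+2+\frac{\log(2nDN^e)}{\log\lambda},$$
and the assertion follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainp}

All implied constants in this section are absolute. Passing to a subfield over which $h$ is defined can only enlarge its Galois group. So we may assume that $K$ is finitely generated and that $F$ is the algebraic closure of a finitely generated extension of $K$.

Let $\Omega$ be the set of the $n=2g+2$ branch points of $C_f$, and $\Omega_0$ the set of roots of $h$. Then $r=n-m\le1+\deg p$. After a change of coordinate over $K$ we may assume that $\Omega\subset F$. Put $J=J(C_f)$, let $T$ be its $2$-adic Tate module, and let $V=T\otimes\C_2$.

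{\bf Step 1}. Fix an embedding $\iota:F\to\C_2$. Let $Y_0$ be the set of codes $\L(z)$, where $z$ agrees with $\iota$ on $\Omega_0$. By Corollary \ref{family}, it is closed, of dimension at most $r$ and degree at most $n^{2r}$.

Each even permutation $\sigma$ of $\Omega_0$ is induced by an automorphism $\tilde\sigma$ of $F$ over $K$. Extend scalars along $\iota\tilde\sigma:F\to\C_2$. This does not change $T$, the action of $\End(J)$ on it, or the description of $T/2T$ in terms of $\Omega$. We obtain a Hodge--Tate filtration $\H_\sigma\subset V$ that is stable under $\End^0(J)\otimes\C_2$. By Theorem \ref{HT},
$$\overline{\H_\sigma}=\L_\sigma/k\cdot1,\qquad\text{where }\L_\sigma=\L(\iota\tilde\sigma|_\Omega).$$
Extend $\sigma$ by the identity outside $\Omega_0$. The map $\iota\tilde\sigma\circ\sigma^{-1}:\Omega\to\C_2$ agrees with $\iota$ on $\Omega_0$. Hence
\begin{equation}\label{inY}
\sigma\L_\sigma\in Y_0.
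\end{equation}
For a subspace $U\subset V$, write $\widehat U$ for the preimage of $\overline U$ in $(k^\Omega)^0$. Its dimension is $1+\dim U$.

{\bf Step 2}. We claim that there is $b=O((r+1)\log n)$ such that every idempotent of $\End^0(J)\otimes\C_2$ has rank at most $b$ or at least $2g-b$ on $V$.

Let $V_1$ and $V_2$ be the image and the kernel of the idempotent, numbered so that $\dim V_1\le\dim V_2$. Put $W_i=\widehat V_i$ and $d=\dim W_1$. Then $\dim W_2=n-d$ and $d\le n/2$. For every $\sigma$ we have
$$\H_\sigma=(\H_\sigma\cap V_1)\oplus(\H_\sigma\cap V_2).$$
Reducing each summand separately, we get
$$\dim(W_1\cap\L_\sigma)+\dim(W_2\cap\L_\sigma)\ge g+2>n/2.$$
So one of the $W_i$ meets $\L_\sigma$ in at least half of its own dimension. By \eqref{dual}, one of the $d$-dimensional spaces $W_1$ and $W_2^\perp$ does so as well. In view of \eqref{inY}, Theorem \ref{mix} applies to $Y=\{W_1,W_2^\perp\}\times Y_0$. It gives $d=O((r+1)\log n)$, which proves the claim.

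{\bf Step 3}. Take $c$ so large that the hypothesis of Theorem \ref{main} implies $2b<g$ and $b\le c(1+\deg p)\log g$. Write $1$ as a sum of orthogonal primitive idempotents in $\End^0(J)\otimes\C_2$, and apply Step 2 to the partial sums. One of the summands must have rank at least $2g-2b>g$.

This summand lies in $D\otimes\C_2$ for a simple factor $D$ of $\End^0(J)$. The representation of $D$ on $V$ comes from a representation over $\Q$, namely singular homology. Hence all primitive idempotents of $D\otimes\C_2$ have the same rank. As this rank exceeds $g$, no two of them are orthogonal, and so $D=\Q$.

Let $A\subset J$ be the abelian subvariety corresponding to $D$, and $B$ its complement. Then $\End(A)=\Z$ and $\dim B\le b<g/2$. This proves (a) and (b).

{\bf Step 4}. Let $a=\dim A>g/2$. Let $H$ be the Hodge group of $A$ and $G={\mathbf G}_m\cdot H$ its Mumford--Tate group. We use three known facts.

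\begin{enumerate}
\item[(i)] Since $\End(A)=\Z$, the complex Lie algebra of $H$ is a sum of an odd number $s$ of isomorphic simple algebras. Its $2a$-dimensional representation is a tensor product of $s$ symplectic minuscule representations of equal dimension \cite{Se}, \cite[\S4]{Pi}.
\item[(ii)] As a group of automorphisms of the rational $2$-adic Tate module of $A$, the group $G_{\Q_2}$ does not depend on the complex embedding of $F$ \cite{De}.
\item[(iii)] The Hodge--Tate filtration of an abelian variety over $\C_2$ is a weight space of a cocharacter, with weights $0$ and $1$, of its Mumford--Tate group over $\C_2$ \cite[Th.~2.1.3 and \S2.3]{CS}.
\end{enumerate}

Suppose that $H\ne\Sp_{2a}$, and put $e=\dim H$. If $s\ge3$, then $e\le s(2a)^{2/s}=O(n^{2/3})$, since $2^s\le2a$. If $s=1$, the representation is a middle exterior power, a spin or half-spin representation, or the $56$-dimensional representation of $E_7$. Then $e=O(\log^2n)$. In all cases $e=O(n^{2/3})$.

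By (ii) and (iii), the $a$-dimensional spaces $U_\sigma=\H_\sigma\cap(T_2(A)\otimes\C_2)$ are weight spaces of cocharacters of the single group $G_{\C_2}$. A dominant cocharacter with weights $0,1$ takes the value $0$ or $1$ on each simple root, and it is determined by these values. So the $U_\sigma$ lie in at most $2^e$ orbits of $G$ on the Grassmannian.

Each orbit has a dense cell of the form $\{(1+\xi)U\}$. Here $\xi$ runs through the opposite nilradical, a vector space of dimension at most $e$. The Pl\"ucker coordinates of $(1+\xi)U$ have degree at most $a$ in $\xi$. By Lemma \ref{degree}, all the spaces $\widehat U_\sigma$ lie in a closed set $X$ of dimension at most $e$ and degree at most $(2n)^e$.

We have $\widehat U_\sigma\subset\L_\sigma$. By \eqref{inY}, Theorem \ref{mix} applies with $d=a+1\le n/2$ and $Y=X\times Y_0$. This set has dimension at most $e+r$ and degree at most $2^{e+r}(2n)^en^{2r}$. Therefore
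$$g/2<a=O\bigl((r+n^{2/3})\log n\bigr).$$
For $c$ large enough this contradicts $g>c(1+\deg p)\log g$, a condition which also forces $g$ to be large. This proves (c). \qed

\section{One additional root}\label{last}

\begin{proof}[Proof of Theorem \ref{oneroot}]
Here $m=2g+1$. Let $\Omega_0\subset\F_q$ be the set of roots of $\bar h$, and $\Omega=\Omega_0\cup\{\bar t\}$. Choose in each class modulo $1$ the vector that vanishes at $\bar t$. This identifies $J(C_f)_2$ with $(\F_2^{\Omega_0})^0$, on which the standard form is nondegenerate.

For $s\in k$ put
$$L_s=\Bigl\{\Bigl((\sqrt\alpha+s)\,u(\alpha)\big/\sqrt{\bar h'(\alpha)}\Bigr)_{\alpha\in\Omega_0}\ \Big|\ u\in k[x],\ \deg u<g\Bigr\}.$$
This space has dimension $g$. It is isotropic, because $(x+s^2)u_1u_2$ has degree at most $m-2$ when $\deg u_i<g$. So $L_s$ is its own orthogonal complement in $(k^{\Omega_0})^0$. The vectors of $\RS(\Omega)$ that vanish at $\bar t$ form the space $L_{s_0}$, where $s_0^2=\bar t$.

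Let $\theta$ be the operator on $J(C_f)_2$ induced by an endomorphism. Take $v,w\in L_s$ corresponding to two monomials $u$. Then $\langle\theta v,w\rangle$ is a polynomial in $s$ of degree at most $2$ with coefficients in $\F_q$. By Theorem \ref{HT} it vanishes at $s_0\notin\F_{q^2}$, so it vanishes identically. Thus $\theta L_s\subset L_s$ for {\sl every} $s\in k$.

Now take $s=\sqrt\alpha$ with $\alpha\in\Omega_0$. Then $L_s$ is $\RS(\Omega_0\setminus\{\alpha\})$, extended by zero. It contains the characteristic function $e_\alpha$ of $\Omega_0\setminus\{\alpha\}$. It contains no other nonzero vector $v$ over $\F_2$. Indeed, each nonzero word has at least $g+1$ nonzero entries, while $v$ and $v+e_\alpha$ have $2g$ between them.

Hence $\theta e_\alpha=c_\alpha e_\alpha$ with $c_\alpha\in\F_2$. The $e_\alpha$ span $J(C_f)_2$, and their only relation is $\sum e_\alpha=0$. So all $c_\alpha$ are equal and $\theta$ is a scalar. Since $\End(J(C_f))\otimes\F_2$ acts faithfully on $J(C_f)_2$, the ring $\End(J(C_f))$ has rank $1$.
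\end{proof}

\begin{ex}
Let $m\ge5$ be odd and let $q$ be a power of $2$ with $q>1$ and $m\mid q-1$. Let $\zeta$ be a root of unity of odd order not dividing $q^2-1$. Then for every algebraic integer $\beta$ the jacobian of
$$y^2=(x-\zeta-2\beta)(x^m-1)$$
has endomorphism ring $\Z$.
\end{ex}

\end{document}
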